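\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\df}{\delta_\flat}

\title[Fractal Weyl bounds beyond the Hilbert--Schmidt exponent]
{Fractal Weyl bounds for hyperbolic manifolds\\ beyond the Hilbert--Schmidt exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dyatlov showed that a convex co-compact hyperbolic manifold with limit set of dimension $\delta$ has $\mathcal O(R^{2(\delta-\sigma)+})$ resonances with real part at least $\sigma>\delta/2$ in a unit window at height $R$. We lower this exponent for every manifold with $\delta>0$, in every dimension and for every $\sigma>\delta/2$. The gain is explicit in terms of a number $\df<\delta$, which for groups with algebraic entries is the supremum of the critical exponents of reducible subgroups. We also show that only finitely many resonances lie to the right of any line beyond $\max(\df,\delta/2)$. The proofs rest on a Schatten class version of the fractal uncertainty principle.
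\end{abstract}

\maketitle
\addtocounter{section}{1}

This paper concerns the density of scattering resonances of a convex co-compact hyperbolic manifold $M=\Gamma\backslash\mathbb H^n$. These are the poles of the meromorphic continuation of $(-\Delta-\frac{(n-1)^2}4-\lambda^2)^{-1}$, and we count them with multiplicity:
$$
\mathcal N(R,\beta)=\#\{\lambda:\ R\le\Re\lambda\le R+1,\ \Im\lambda\ge-\beta\},\qquad
\sigma:=\frac{n-1}2-\beta .
$$
In the variable $\frac{n-1}2-i\lambda$, the counted resonances have real part at least $\sigma$. Let $\delta$ be the dimension of the limit set $\Lambda$. We assume throughout that $\delta>0$. Dyatlov \cite[Theorem 1]{Dy} proved that for all $\varepsilon>0$
\begin{equation}\label{e:old}
\mathcal N(R,\beta)\le CR^{\min(2(\delta-\sigma),\,\delta)+\varepsilon},\qquad R\to\infty .
\end{equation}

Our improvement involves one more invariant. Let $\mathbb S^d$, $1\le d\le n-1$, be the smallest round sphere containing $\Lambda$. The action on this sphere embeds $\Gamma$ in $\mathrm O(d+1,1)$. For proper nonzero subspaces $V,V'\subset\R^{d+2}$ of equal dimension put
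$$
\mathcal T(V,V';T,\rho)=\{\gamma\in\Gamma:\ \|\gamma\|\le T,\ \dist(\gamma V,V')\le\rho\},
$$
where the distance between subspaces is that between their orthogonal projections. Define $\df$ as the infimum of those $s$ for which there is $K$ such that
\begin{equation}\label{e:flat}
|\mathcal T(V,V';T,T^{-K})|\le T^s\quad\text{for all $V,V'$ and all large $T$.}
\end{equation}

\begin{theo}\label{t:main}
We always have $\df<\delta$. Put $\sigma_\Gamma=\min(\df,d/2)$, and let $\beta\ge0$ be such that $\sigma>\delta/2$. If $\sigma\le\sigma_\Gamma$, then for each $\varepsilon>0$
\begin{align}
\mathcal N(R,\beta)&\le CR^{m(\sigma)+\varepsilon},\qquad R\to\infty,\label{e:new}\\
m(\sigma)&:=2(\delta-\sigma)-(\delta-\df)\,\frac{2\sigma-\delta}{2\sigma_\Gamma-\delta}.\label{e:m}
\end{align}
If $\sigma>\sigma_\Gamma$, then $\mathcal N(R,\beta)=0$ for all large $R$.
\end{theo}

The next theorem estimates $\df$. A subgroup is called \emph{reducible} if it preserves a proper nonzero subspace of $\R^{d+2}$.

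\begin{theo}\label{t:flat}
{\rm(1)} We have $\df<\delta$ and $\df\le\max(\delta/2,\,d-1)$.

{\rm(2)} If the matrices of $\Gamma\subset\mathrm O(d+1,1)$ have algebraic entries, then $\df$ is the supremum of the critical exponents of the reducible subgroups of $\Gamma$.
\end{theo}

We now compare these statements with earlier work.

\smallskip\noindent 1. The exponent $\delta$ in \eqref{e:old} goes back to Zworski \cite{Zw}, Guillop\'e--Lin--Zworski \cite{GLZ} and Datchev--Dyatlov \cite{DD}. Naud \cite{Na14} first lowered it for $\sigma>\delta/2$, on surfaces. The later improvements of \eqref{e:old} also concern surfaces. Cunningham \cite{Cu} obtained the exponent $4(\delta-\sigma)-\beta_F/2$, where $\beta_F\in(0,\delta]$ is a Fourier decay exponent of the Patterson--Sullivan measure. Soares obtained $\delta-(2+\beta_F/\delta)(\sigma-\delta/2)$ in \cite{So26}, and $\delta-4(\sigma-\delta/2)$ on average over $R$ in \cite{So23}. For general manifolds of dimension $n\ge3$ we know of no earlier improvement of \eqref{e:old} outside resonance free strips.

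\smallskip\noindent 2. For $n\ge3$ and $\delta>n-2$, Theorems \ref{t:main} and \ref{t:flat} give a bound which involves only $n$ and $\delta$: one may use in \eqref{e:new} the exponent
$$
\delta-\frac{2\sigma-\delta}{n-1-\delta}.
$$
The exponent in \eqref{e:old} is $\delta-(2\sigma-\delta)$.

\smallskip\noindent 3. Resonance free strips at high frequency were found by Naud \cite{Na05}, Stoyanov \cite{St}, Dyatlov--Zahl \cite{DZ}, Bourgain--Dyatlov \cite{BD17,BD18} and Cohen--Dyatlov \cite{CD}, among others. Jakobson and Naud \cite{JN} conjectured for surfaces that the optimal strip ends at $\sigma=\delta/2$. Theorem \ref{t:main} gives the finiteness part of this prediction whenever $\df\le\delta/2$. By Theorem \ref{t:flat} this includes all surfaces.

It also includes a dense set of Schottky subgroups of $\mathrm{SL}_2(\mathbb C)$. Indeed, by weak approximation we can perturb the generators into $\mathrm{SL}_2(\mathbb Q(i))$ so that they generate a $5$-adic Schottky group at one place over $5$ and are integral at the other. Then no nontrivial element has real trace. So all reducible subgroups are elementary and $\df=0$.

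\smallskip\noindent 4. Two stronger statements are not proved here. When $\sigma_\Gamma>\delta/2$ we do not decide whether infinitely many resonances have real part between $\delta/2$ and $\sigma_\Gamma$. Nor do we obtain an exponent which vanishes at the edge of the gap, since $m(\sigma_\Gamma)>0$. The matrix estimates behind Theorem \ref{t:main} can be sharp; see the remark after Corollary \ref{c:matrix}.

\medskip\noindent\textbf{Outline of the proof of Theorem \ref{t:main}.}
The bound \eqref{e:old} comes from the Hilbert--Schmidt norm of an oscillatory operator restricted to a neighborhood of $\Lambda$. We use the same operator, from \cite{Dy}, but estimate a Schatten norm $\|\cdot\|_p$ with $p>2$. This reduces to estimating submatrices of the discrete Fourier transform indexed by M\"obius images of $\Lambda$.

Suitably normalized, these norms are submultiplicative across scales (\S\ref{s:matrices}), like the operator norms for Cantor sets in Dyatlov--Jin \cite{DJ}. If they grow too fast, there is therefore a set which is nearly extremal at all scales. We show that inserting random phases between two scales destroys near extremality.

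The group supplies these phases. A small piece of $\Lambda$ is the image of a large piece under a M\"obius map, whose pole is determined by the preceding elements of $\Gamma$. If the extremal set has dimension above $\df$, then independent resampling of these elements makes the law of the pole have Fourier decay (\S\ref{s:random}). An entropy argument finds a scale at which resampling costs almost nothing (\S\ref{s:extremal}). So extremal sets have dimension at most $\df$, and for such sets elementary bounds suffice.

Arguing from an extremal exponent is in the spirit of Hochman \cite{Ho} and Shmerkin \cite{Sh}. The choice of scale resembles the entropy decrement argument of Tao \cite{Ta}.

\section{Fourier matrices of the limit set}\label{s:matrices}

In this section we state the main estimate, Proposition \ref{p:main}, and develop the linear algebra needed for its proof. We write $e(t)=e^{2\pi it}$ and take logarithms in base $2$. The signs $\lesssim,\asymp$ allow constant factors. The sign $\lessapprox$ allows a factor $C_\varepsilon N^\varepsilon$ for every $\varepsilon>0$, where $N$ is the current large parameter.

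\subsection{Geometry}
In \S\S\ref{s:matrices}--\ref{s:extremal} we replace $\Gamma$ by its intersection with $G=\mathrm{SO}_0(d+1,1)$. This preserves $\Lambda$ and the bounds \eqref{e:flat}. Identify $\mathbb S^d$ with $\R^d\cup\{\infty\}$ and $\mathbb H^{d+1}$ with the upper half-space, with base point $o=(0,1)$. Put $\iota(z)=z/|z|^2$. A M\"obius map which does not fix $\infty$ has the form
\begin{equation}\label{e:mob}
g(z)=g\infty+L_g\,\iota(z-g^{-1}\infty),\qquad L_g\in\R^+\mathrm O(d).
\end{equation}

Let $f$ be any M\"obius map, $y\in f(\Lambda)\cap\R^d$, and $0<r\le\diam f(\Lambda)$. The point $(y,r)$ is at bounded distance from the convex hull of $f(\Lambda)$. By convex co-compactness there is $\gamma\in\Gamma$ such that $f\gamma o$ is at bounded distance from $(y,r)$. Equivalently,
\begin{equation}\label{e:track}
z\mapsto r^{-1}(f\gamma(z)-y)\quad\text{lies in a fixed compact set of M\"obius maps.}
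\end{equation}
The set $\Lambda$ is Ahlfors $\delta$-regular \cite{Su}. It follows that the intersection of $f(\Lambda)$ with a unit cube is covered by $\mathcal O(N^\delta)$ balls of radius $1/N$, uniformly in $f$.

\subsection{The main estimate}
Let $N$ be a power of $2$. Call $X\subset\mathbb Z^d\cap[0,N)^d$ \emph{$N$-admissible} if there is a M\"obius map $f$ such that each cube $N^{-1}(x+[0,1)^d)$, $x\in X$, meets $f(\Lambda)$. Then $|X|\lesssim N^\delta$. For $N$-admissible sets $X,Y$ and $2<p<\infty$ put
$$
F(X,Y)=\big(N^{-\delta/2}e(x\cdot y/N)\big)_{x\in X,\,y\in Y},\qquad
\mathbf z(X)=\max_{Y\ne\emptyset}\frac{\|F(X,Y)\|_p^p}{|Y|},
$$
$$
\tau_p=\limsup_{N\to\infty}\max_X\frac{\log \mathbf z(X)}{\log N},\qquad
\tau_\infty=\limsup_{N\to\infty}\max_{X,Y}\frac{\log\|F(X,Y)\|}{\log N}.
$$
Define $\tau_p^s,\tau^s_\infty$ in the same way, with the restriction $|X|\le N^s$. Unitarity of the Fourier transform and the identity $\|F(X,Y)\|_2^2=N^{-\delta}|X||Y|$ give
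\begin{equation}\label{e:trivial}
\tau_\infty\le\frac{d-\delta}2,\qquad \tau_p\le(p-2)\tau_\infty,\qquad
\tau_p^s\le(p-2)\tau_\infty+s-\delta .
\end{equation}

\begin{prop}\label{p:main}
If $2<p<\infty$ and $s>\df$, then $\tau_p\le\max(0,\tau_p^s)$.
\end{prop}

When $\Lambda=\mathbb S^d$ this follows from \eqref{e:trivial}. For the proof we may therefore assume that $\infty\notin\Lambda$.

\begin{corr}\label{c:matrix}
Put $c=\max(0,\sigma_\Gamma-\delta/2)$. Then $\tau_\infty\le c$, and $\tau_p\le0$ whenever $(p-2)c\le\delta-\df$.
\end{corr}

\begin{proof}
Suppose that $\tau_\infty>0$ and let $s>\df$. For large $p$ we have $0<p\tau_\infty-\delta\le\tau_p\le\tau_p^s\le p\tau_\infty^s$. Thus $\tau_\infty^s=\tau_\infty$. By transposition, the exponent $\tau_\infty$ is also attained with $|Y|\le N^s$. Hence for large $p$
$$
p\tau_\infty-s\le\tau_p\le\tau_p^s\le(p-2)\tau_\infty+s-\delta ,
$$
that is, $\tau_\infty\le s-\delta/2$. With \eqref{e:trivial} this gives $\tau_\infty\le c$. The second claim follows from Proposition \ref{p:main} and \eqref{e:trivial} by letting $s\to\df$.
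\end{proof}

\noindent\textbf{Remark.} Suppose that a subgroup of $\Gamma$ has critical exponent $\df>\delta/2$ and limit set in a sphere of dimension at most $d/2$. That limit set has dimension at least $\df$ \cite{BJ}. Place two M\"obius images of it in orthogonal coordinate planes. This gives matrices $F(X,Y)$ with constant entries and $|X|,|Y|\ge N^{\df-o(1)}$. Both parts of Corollary \ref{c:matrix} are then sharp.

\subsection{Factorization}
We often use the following fact, proved by expanding $\Psi$ in a Fourier series.

\smallskip\noindent(S) \emph{Let $\xi_x,\eta_y$ range over a bounded subset of a Euclidean space. Multiplying a matrix or integral kernel by $\Psi(\xi_x,\eta_y)$ increases its operator and Schatten norms by a factor $\lesssim\|\Psi\|_{C^k}$, where $k$ depends only on the dimension.}
\smallskip

Let $\mathcal I,\mathcal J$ be finite sets. Consider operators $A=\bigoplus_{b\in\mathcal J}A_b$ and $B=\bigoplus_{a\in\mathcal I}B_a$, where the rows of each $A_b$ are indexed by $\mathcal I$ and the columns of each $B_a$ by $\mathcal J$. The target of $A$ and the domain of $B$ are both $\ell^2(\mathcal I\times\mathcal J)$. Denote by $\pi_A(a,b)$ and $\pi_B(a,b)$ the diagonal entries of $(AA^*)^{p/2}$ and $(B^*B)^{p/2}$.

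\begin{lemm}\label{l:product}
Let $w$ be a function on $\mathcal I\times\mathcal J$ with $|w|\le1$. Then
\begin{equation}\label{e:prod1}
\|BwA\|_p^p\le\sum_{a,b}|w(a,b)|^2\pi_A(a,b)\pi_B(a,b).
\end{equation}
If $\|B_a1_S\|_p^p\le Z|S|$ for all $a$ and all $S\subset\mathcal J$, then
\begin{equation}\label{e:prod2}
\|BwA\|_p^p\le2(1+\log|\mathcal J|)^p\,Z\,\|wA\|_p^p .
\end{equation}
\end{lemm}

\begin{proof}
Consider the family $(B^*B)^{p\zeta/4}w(AA^*)^{p\zeta/4}$. For $\Re\zeta=0$ it is a contraction. For $\Re\zeta=1$ its squared Hilbert--Schmidt norm is the right side of \eqref{e:prod1}, because one outer factor is diagonal in $a$ and the other in $b$. At $\zeta=2/p$ it has the same nonzero singular values as $BwA$. Complex interpolation gives \eqref{e:prod1}.

For \eqref{e:prod2}, absorb $w$ into $A$. Given $a$ and $S$, the diagonal of $(1_SB_a^*B_a1_S)^{p/2}$ is at most $2Z$ on at least half of $S$. Start with $S=\mathcal J$, remove these columns, and repeat. We get $B=\sum_jB^jw_j$ with at most $1+\log|\mathcal J|$ terms. Here $B^j$ is $B$ restricted to the columns present at step $j$, and $w_j$ is the indicator of those removed at that step. Apply \eqref{e:prod1} to each $B^jw_jA$.
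\end{proof}

Now let $N=N_1N_2$. Write $x=N_2a+x'$ and $y=N_1b+y'$, with $a,y'\in[0,N_1)^d$ and $x',b\in[0,N_2)^d$. Let $\bar X,\bar Y$ be the sets of values of $a,b$, and let $X_a,Y_b$ be the corresponding sets of values of $x',y'$. All these sets are admissible. We have
$$
e(x\cdot y/N)=e(x'\cdot b/N_2)\,e(a\cdot y'/N_1)\,e(x'\cdot y'/N),
$$
and (S) applies to the last factor and to its inverse. Therefore
\begin{equation}\label{e:fft}
\|F(X,Y)\|_p\asymp\|BA\|_p,\qquad A_b=F(\bar X,Y_b),\quad B_a=F(X_a,\bar Y).
\end{equation}
By \eqref{e:prod2},
\begin{equation}\label{e:submult}
\mathbf z(X)\lessapprox \mathbf z(\bar X)\max_a\mathbf z(X_a).
\end{equation}
If $|\bar X|=1$ then $\|A_b\|_p^p=(N_1^{-\delta}|Y_b|)^{p/2}\lesssim N_1^{-\delta}|Y_b|$. If $|\bar Y|=1$ then $\|B_a\|_p\lesssim1$. So \eqref{e:prod2} also gives
\begin{equation}\label{e:local}
\|F(X,Y)\|_p^p\lessapprox
\begin{cases}N_1^{-\delta}N_2^{\tau_p}|Y|&\text{if }|\bar X|=1,\\
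N_1^{\tau_p}|Y|&\text{if }|\bar Y|=1.\end{cases}
\end{equation}

\subsection{Random phases}
The next lemma is the source of the gain over \eqref{e:submult}.

\begin{lemm}\label{l:phases}
Assume that $\tau:=\tau_p>0$. For each $\eta>0$ there is $\eta'>0$ with the following property. Let $N=q^2$, where $q$ is a power of $16$, and let $A,B$ be as in \eqref{e:fft} with $N_1=N_2=q$. Let $\psi:\bar X\to\R^d$ be random, with respect to a measure of mass at most $1$, and suppose that
\begin{equation}\label{e:decor}
\big|\E\,e\big((\psi(a)-\psi(a'))\cdot(b-b')\big)\big|\lesssim q^{-\eta}
\quad\text{when }|a-a'|,\,|b-b'|\ge q^{3/4}.
\end{equation}
Then, with $\Theta(a,b)=e(\psi(a)\cdot b)$, we have $\E\|B\Theta A\|_p^p\lesssim N^{\tau-\eta'}|Y|$.
\end{lemm}

\begin{proof}
1. Let $H$ be either $A_bA_b^*$, with $Z=q^\tau|Y_b|$, or $1_SB_a^*B_a1_S$, with $Z=q^\tau|S|$. Let $I$ run over the dyadic cubes of side $q^{3/4}$. Only $\mathcal O(q^{\delta/4})$ of them meet $\bar X$, so by \eqref{e:local} we have in both cases
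$$
\tr H^{p/2}\lessapprox Z,\qquad\sum_I\tr(1_IH1_I)^{p/2}\lessapprox q^{-\tau/4}Z .
$$
Let $P$ be the spectral projection of $H$ for $[\lambda^2,4\lambda^2)$, and put
$$
P^\sharp(x)=\sum_{|x'-x|<q^{3/4}}|P(x,x')|^2 .
$$
Since $\lambda^2P\le H$, the contraction $\bigoplus_I1_IP$ satisfies $\|\cdot\|_2^2\lessapprox\lambda^{-p}Z$ and $\|\cdot\|_p^p\lessapprox q^{-\tau/4}\lambda^{-p}Z$. Also $\|1_IP1_{I'}\|_2\le\|1_IP\|_4\|1_{I'}P\|_4$. By H\"older's inequality, with $\eta_0=\frac\tau4\min(1,\frac2{p-2})$,
\begin{equation}\label{e:near}
\tr P\lessapprox\lambda^{-p}Z,\qquad
\sum_xP^\sharp(x)\lesssim\sum_I\|1_IP\|_4^4\lessapprox q^{-\eta_0}\lambda^{-p}Z .
\end{equation}

2. We use the $\mathcal O(\log q)$ dyadic values $q^{-d}\le\lambda\lesssim q^{\delta/2}$. For $H=1_SB_a^*B_a1_S$ denote the projections by $Q_a$. By \eqref{e:near}, at least half of the columns $b\in S$ satisfy, for all these $\lambda$,
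\begin{equation}\label{e:columns}
Q_a(b,b)\lessapprox\lambda^{-p}q^\tau,\qquad Q_a^\sharp(b)\lessapprox\lambda^{-p}q^{\tau-\eta_0}.
\end{equation}
Remove such columns repeatedly to write $B=\sum_jB^jw_j$, as in Lemma \ref{l:product}. Then decompose $A$ and each $B^j$ dyadically by singular values. Singular values below $q^{-d}$ give terms of norm $\mathcal O(1)$ and rank at most $|Y|$, which we may ignore.

Each of the remaining $\mathcal O(\log^3q)$ terms of $B\Theta A$ has Schatten norm at most $4\lambda_1\lambda_2\|U\|_p$, where
$$
U=Qw\Theta P,\qquad P=\bigoplus_bP_b,\quad Q=\bigoplus_aQ_a .
$$
Here $P_b$ satisfies \eqref{e:near} with $\lambda=\lambda_1$, and $w$ is the indicator of a set on which \eqref{e:columns} holds with $\lambda=\lambda_2$. None of $P,Q,w$ is random.

3. Put $Z'=(\lambda_1\lambda_2)^{-p}N^\tau|Y|$. Then $\|U\|\le1$ and
$$
\|U\|_2^2=\sum_{a,b}w(a,b)P_b(a,a)Q_a(b,b)\lessapprox Z'.
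$$
Next, $\|U\|_4^4$ is the sum of
$$
Q_a(b',b)P_b(a,a')\cdot Q_{a'}(b,b')P_{b'}(a',a)\cdot e\big((\psi(a)-\psi(a'))\cdot(b-b')\big)
$$
over all $a,a',b,b'$ such that $w=1$ on $\{a,a'\}\times\{b,b'\}$. By the inequality $2|uv|\le|u|^2+|v|^2$ and symmetry,
$$
\E\|U\|_4^4\le\sum_{a,a',b,b'}w(a,b)|P_b(a,a')|^2|Q_a(b,b')|^2\,
\big|\E\,e\big((\psi(a)-\psi(a'))\cdot(b-b')\big)\big| .
$$
The terms covered by \eqref{e:decor} contribute $\lessapprox q^{-\eta}Z'$. The others contribute $\lessapprox q^{-\eta_0}Z'$, by \eqref{e:near} and \eqref{e:columns}. For $p\ge4$ we conclude from $\|U\|_p^p\le\|U\|_4^4$. For $2<p<4$ we use H\"older's inequality between the exponents $2$ and $4$.
\end{proof}

\section{Random products in the group}\label{s:random}

In this section we prove the Fourier decay needed for \eqref{e:decor}. Since $\infty\notin\Lambda$, the points $\gamma\infty$, $\gamma\in\Gamma\setminus\{1\}$, form a bounded set, and $|L_\gamma|\asymp\|\gamma\|^{-1}$.

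Fix $s'>\df$. An \emph{$\ell$-chain} is a sequence of independent random elements $g_1,g_2,\dots$ of $\Gamma$ such that
\begin{equation}\label{e:chain}
\|g_j\|\asymp2^\ell,\quad |g_j^{-1}\infty-g_{j+1}\infty|\gtrsim1\quad\text{always};\qquad
\max_\gamma\PP(g_j=\gamma)\lesssim2^{-s'\ell}.
\end{equation}
The number of terms and the implied constants are fixed, and $\ell$ is large in terms of them. The exponents in the lemmas below depend only on $\Gamma$ and $s'$.

By \eqref{e:mob}, a product $g=g_1\cdots g_i$ satisfies
$$
\|g\|\asymp2^{i\ell},\qquad g\infty=g_1\infty+\mathcal O(2^{-\ell}),\qquad g^{-1}\infty=g_i^{-1}\infty+\mathcal O(2^{-\ell}).
$$
So $g$ determines $g_1o$ up to bounded distance, and by induction it determines all its factors up to $\mathcal O(1)$ choices. Grouping the terms of an $\ell$-chain $i$ at a time therefore gives an $i\ell$-chain. Inverting the terms and reversing their order also gives a chain.

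\subsection{Escape from subvarieties}
Let $\mathcal P$ be the space of restrictions to $G$ of polynomials of degree at most $2d^2$ in the matrix entries. Give it a Euclidean norm and put $r=\dim\mathcal P$. The following is a quantitative form of the escape argument of Eskin--Mozes--Oh \cite{EMO}.

\begin{lemm}\label{l:escape}
There are $K_1,\eta_1>0$ such that for each $\ell$-chain and each $P\in\mathcal P\setminus0$
$$
\PP\big(|P(g_1\cdots g_r)|\le2^{-K_1\ell}\|P\|\big)\le2^{-\eta_1\ell}.
$$
\end{lemm}

\begin{proof}
For a nonzero subspace $E\subset\mathcal P$ put $E^g=\{P(g\,\cdot):P\in E\}$. Call $g$ a $\rho$-zero of $E$ if $|P(g)|\le\rho\|P\|$ for all $P\in E$.

1. We claim that there are $C_1,C_2$ such that the following holds for large $T$ and $\rho\le T^{-C_2}$. If $E$ has a $\rho$-zero of norm at most $T$, then
$$
\{g\in G:\|g\|\le T,\ \dist(E^g,E)\le\rho\}
$$
is covered by $C_1$ sets $\{g:\dist(gV,V')<1/T\}$, with $V,V'\subset\R^{d+2}$ proper and nonzero.

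If $E$ has an exact zero, then it is not $G$-invariant. Its stabilizer is thus a proper closed subgroup, with at most $C_1$ components because it is semialgebraic of bounded complexity. By Di Scala--Olmos \cite{DO}, a proper connected Lie subgroup of $G$ is reducible. So the stabilizer is covered by $C_1$ sets $\{g:gV=V'\}$.

By compactness, for each $T$ the claimed property then holds for all sufficiently small $\rho$. The supremum of such $\rho\le1$ is a positive semialgebraic function of $T$, by the Tarski--Seidenberg theorem. Hence it exceeds $T^{-C_2}$ for some $C_2$ and all large $T$.

2. Let $p_k(\rho)$ be the supremum, over $\dim E=k$, of the probability that $g_k\cdots g_r$ is a $\rho$-zero of $E$. We show by downward induction that $p_k(2^{-A_k\ell})\le2^{-\epsilon_k\ell}$ for some $A_k,\epsilon_k>0$. The case $k=1$ is the lemma. The case $k=r$ holds because $1\in\mathcal P$.

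Let $k<r$ and $\rho=2^{-A_k\ell}$, and fix $E$ for which the probability is nonzero. Let $g,g'$ be independent copies of $g_k$. By the Cauchy--Schwarz inequality, the square of our probability is at most the probability that $g_{k+1}\cdots g_r$ is a $2^{C\ell}\rho$-zero of both $E^g$ and $E^{g'}$.

If $\dist(E^g,E^{g'})\ge\sqrt\rho$, such a point is a $2^{C\ell}\sqrt\rho$-zero of a $(k+1)$-dimensional space depending only on $g,g'$. For large $A_k$ this case contributes at most $2^{-\epsilon_{k+1}\ell}$.

Otherwise $\dist(E^{gg'^{-1}},E)\le2^{C\ell}\sqrt\rho$. Take $s''\in(\df,s')$ and the corresponding $K$ in \eqref{e:flat}. For large $A_k$, step 1 applies with $T=2^{(K+r+3)\ell}$. Given $g'$, it confines $g$ to $C_1$ sets $\mathcal T(g'^{-1}V,V';C2^\ell,1/T)$. By \eqref{e:flat} and \eqref{e:chain} this has probability $\lesssim2^{(s''-s')\ell}$, which completes the induction.
\end{proof}

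We record a consequence for spheres. Let $P(z)=c_0+c_1\cdot z+c_2|z|^2$ have coefficient vector of norm $\gtrsim1$. There is $K_2$ such that for chains with $i\ge r$ terms
\begin{equation}\label{e:spheres}
\PP\big(|P(g_1\cdots g_i\infty)|\le2^{-K_2\ell}\big)\le2^{-\eta_1\ell}.
\end{equation}
To see this, use linear coordinates in which $z\in\R^d$ is represented by the null vector $(1,z,|z|^2)$. Condition on $z'=g_{r+1}\cdots g_i\infty$ and represent it by a unit null vector $v$. For $g=g_1\cdots g_r$ we have $gv=j\cdot(1,gz',|gz'|^2)$ with $|j|\lesssim2^{r\ell}$. Thus $jP(gz')$ is a matrix coefficient of $g$. Its norm in $\mathcal P$ is $\gtrsim1$ because $G$ is irreducible, and Lemma \ref{l:escape} applies.

\subsection{Fourier decay}
We use the following theorem of He and de Saxc\'e \cite[Theorem 2.1]{HS}, which extends Bourgain's result for $\R$.

\smallskip\noindent\emph{Let $\mathbb A$ be a finite-dimensional normed semisimple real algebra and $\kappa>0$. There are $k\in\mathbb N$ and $\epsilon>0$ such that the following holds for small $\Delta>0$. Let $Y_1,\dots,Y_k\in\mathbb A$ be independent, with $|Y_j|<\Delta^{-\epsilon}$ and
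$$
\PP\big(|\det\nolimits_{\mathbb A}(Y_j-Y)|\le\Delta^\epsilon\big)\le\Delta^{\epsilon\kappa/2},\qquad
\PP\big(\dist(Y_j,W)<\rho\big)\le\Delta^{-\epsilon}\rho^\kappa
$$
for all $Y\in\mathbb A$, all proper affine subspaces $W$, and $\Delta\le\rho\le1$. Then $|\E\,e(\Xi(Y_1\cdots Y_k))|\le\Delta^{\epsilon^2\kappa/2}$ for each linear form $\Xi$ with $\Delta^{-1+\epsilon}\le\|\Xi\|\le\Delta^{-1-\epsilon}$.}
\smallskip

Here $\det_{\mathbb A}$ is the determinant of left multiplication. We take for $\mathbb A$ the linear span of $\mathrm{SO}(d)$. This is $\R$ for $d=1$, $\mathbb C$ for $d=2$, and the full matrix algebra for $d\ge3$. The reduction to this theorem below follows Bourgain--Dyatlov \cite{BD17}; see also Li--Naud--Pan \cite{LNP}.

\begin{lemm}\label{l:fourier}
There are $K\in4\mathbb N$, $K\ge8K_2$, and $\eta_2\in(0,\eta_1]$ with the following property. Let $g_1,\dots,g_K$ be an $\ell$-chain. Let $\chi$ be a M\"obius map with $|L_\chi|\asymp1$, whose pole is at distance $\asymp1$ from all values of $g_1\infty$. Then
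$$
\big|\E\,e\big(\xi\cdot\chi(g_1\cdots g_K\infty)\big)\big|\le2^{-\eta_2\ell}
\qquad\text{for }2^{K\ell/4}\le|\xi|\lesssim2^{K\ell}.
$$
\end{lemm}

\begin{proof}
The number $\kappa$ is fixed in step 2 and depends only on $\Gamma,s'$. It determines $k$ and $\epsilon$. We then take a large integer $l$ and put $K=4(3k+4)l$.

1. Choose $j_0$ so that $\Delta^{-1}:=2^{-j_0\ell}|\xi|$ lies in $[2^{l\ell},2^{(l+1)\ell})$. Then $(3k+2)l\le j_0\le K-l$. Write
$$
g_1\cdots g_{j_0}=u_0v_1u_1\cdots v_ku_k=:w,
$$
where each $v_j$ has $l$ terms, $u_1,\dots,u_k$ have $2l$ terms each, and $u_0$ has at least $2l$ terms. Let $z,z'$ be independent copies of $g_{j_0+1}\cdots g_K\infty$. The square of the quantity to be estimated is at most $\E\,e(\xi\cdot(\chi wz-\chi wz'))$.

Condition on $z,z'$ and all $u_j$. Let $|u|$ denote the number of terms of $u$. The matrices
$$
Y_j=2^{(|u_{j-1}|+l)\ell}\,D(u_{j-1}v_j)(u_j\infty)\in\R^+\mathrm{SO}(d)
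$$
are independent and have norm $\asymp1$. By the chain rule and \eqref{e:mob},
\begin{gather*}
\xi\cdot(\chi wz-\chi wz')=\Xi(Y_1\cdots Y_k)+\mathcal O(\Delta^{-1}2^{-2l\ell}),\\
\Xi(Y):=2^{(2l-j_0)\ell}\,\xi\cdot D\chi(u_0\infty)\,Y(u_kz-u_kz').
\end{gather*}
The error is $\mathcal O(2^{-\ell})$, and $\|\Xi\|\asymp\Delta^{-1}|z-z'|$. By \eqref{e:spheres}, $|z-z'|\ge2^{-K_2\ell}$ outside an event of probability $2^{-\eta_1\ell}$. Then $\|\Xi\|$ is in the required range, provided $\epsilon l>K_2$.

2. It remains to check non-concentration. Let $P$ be either $\det_{\mathbb A}(\cdot-Y)$ or an affine function on $\mathbb A$ with gradient of length $1$. For $g\in G$ we have $|Dg(0)|=1/\jmath(g)$, where $\jmath$ is a matrix coefficient, and $\jmath(g)^2Dg(0)$ is quadratic in $g$. Hence
$$
\widetilde P(g):=\jmath(g)^{2d^2}P(Dg(0))\in\mathcal P .
$$
Moreover $\|\widetilde P\|\gtrsim1$. For the determinant this holds because $P$ is a monic polynomial on scalar matrices. For affine $P$ it holds because $\R^+\mathrm{SO}(d)$ affinely spans $\mathbb A$.

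Let $1\le i\le l/r$. Write $v_j=gg'$, where $g$ has $ri$ terms, and condition on $g'$. Then $Y_j=D(h_1gh_2)(0)$, where $h_1,h_2\in G$ are given by
$$
h_1(x)=2^{(|u_{j-1}|+ri)\ell}(u_{j-1}x-u_{j-1}\infty),\qquad
h_2(x)=g'u_j\infty+2^{|g'|\ell}Dg'(u_j\infty)x .
$$
Both have norm $\lesssim2^{ri\ell}$, so $\widetilde P(h_1\cdot h_2)$ has norm $\gtrsim2^{-Ci\ell}$. Also $|\widetilde P(h_1gh_2)|\asymp|P(Y_j)|$. Lemma \ref{l:escape} for $i\ell$-chains now gives
$$
\PP\big(|P(Y_j)|\le2^{-K_3i\ell}\big)\le2^{-\eta_1i\ell},
$$
with $K_3\ge\max(2r,\eta_1)$ independent of $l$ and $i$. Put $\kappa=\eta_1/K_3$. Choosing $i=\lfloor\log(1/\rho)/(K_3\ell)\rfloor$, we obtain
$$
\PP(|P(Y_j)|\le\rho)\le2^{\eta_1\ell}\rho^\kappa,\qquad\Delta\le\rho\le1 ;
$$
this is trivial when $i=0$. For large $l$ we have $2^{\eta_1\ell}\le\Delta^{-\epsilon\kappa/2}$. The theorem of He and de Saxc\'e then applies and finishes the proof.
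\end{proof}

\section{Extremal sets}\label{s:extremal}

In this section we prove Proposition \ref{p:main}. Suppose to the contrary that $\tau:=\tau_p>\max(0,\tau_p^s)$. Fix $s'\in(\df,s)$. Take $K,\eta_2$ from Lemma \ref{l:fourier}, and take $\eta'$ from Lemma \ref{l:phases} with $\eta=\eta_2/K$.

\subsection{Extremality at all scales}
For $\theta\in(0,1)$, define $\tau'$ like $\tau_p$, but with $\mathbf z(X)|X|^{-\theta}$ in place of $\mathbf z(X)$. Since $\tau'\ge\tau-\theta\delta$, we can fix $\theta$ so that
\begin{equation}\label{e:theta}
\tau'>\max(\tau-\eta'/2,\ \tau_p^s).
\end{equation}
Take a sequence $R\to\infty$ realizing $\tau'$, and $R$-admissible sets $X$ maximizing $\mathbf z(X)|X|^{-\theta}$. In this section $\lessapprox$ allows factors $R^{o(1)}$ along this sequence. Call $S\subset X$ \emph{large} if $|S|\gtrapprox|X|$.

The function $\mathbf z^{1/p}$ is subadditive under unions. By maximality,
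$$
\mathbf z(S)^{1/p}\ge\big(1-(1-|S|/|X|)^{\theta/p}\big)\,\mathbf z(X)^{1/p}.
$$
Hence every large $S$ satisfies
\begin{equation}\label{e:large}
\mathbf z(S)\gtrapprox R^{\tau'}|X|^\theta .
\end{equation}

A \emph{$t$-cube} is a dyadic cube of side $2^{-t}R$ in $[0,R)^d$. For $x\in X$ and $t<t'$, let $X[x;t,t']$ be the $2^{t'-t}$-admissible set which records the $t'$-cubes meeting $X$ inside the $t$-cube of $x$.

\begin{lemm}\label{l:structure}
Let $0\le t<t'\le\log R$ be integers depending on $R$, and put $N=2^{t'-t}$. Each large set has a large subset $S'$ with the following properties.

{\rm(1)} There is one nonempty $N$-admissible set $Y$ such that
$$
\|F(X[x;t,t'],Y)\|_p^p\gtrapprox N^{\tau'}|Y|\qquad\text{for all }x\in S'.
$$

{\rm(2)} A subset of $S'$ which meets at most one $t'$-cube in each $t$-cube has $\lessapprox N^{-s}|X|$ points.
\end{lemm}

\begin{proof}
By dyadic pigeonholing, pass to a large subset $S$ which is uniform in the following sense. It meets $n_1$ $t$-cubes. In each of them it meets $\asymp n_2$ $t'$-cubes, and each of those contains $\asymp n_3$ points of $S$. Put
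$$
Z_1=2^{t\tau'}n_1^\theta,\qquad Z_2=N^{\tau'}n_2^\theta,\qquad Z_3=(2^{-t'}R)^{\tau'}n_3^\theta .
$$
Up to $R^{o(1)}$, these bound $\mathbf z$ on the pieces of $S$ in the three ranges of scales. By \eqref{e:large}, $\mathbf z(S)\gtrapprox Z_1Z_2Z_3$.

If $n_2$ is smaller than a suitable constant times $N^s$, then \eqref{e:submult} gives $\mathbf z(S)\lessapprox Z_1N^{\tau_p^s}Z_3$. By \eqref{e:theta} this forces $N\lessapprox1$. So in all cases $n_2\gtrapprox N^s$, which proves (2) for every subset of $S$.

Let $\widehat S$ be the set of $t'$-cubes meeting $S$. By \eqref{e:submult}, $\mathbf z(\widehat S)\gtrapprox Z_1Z_2$. Apply \eqref{e:fft} with $N_1=2^t$, $N_2=N$ to a pair $(\widehat S,Y')$ attaining $\mathbf z(\widehat S)$. After dyadic pigeonholing we may assume that $|Y'_b|\asymp n_4$ for all $b\in Y:=\bar Y'$ and
$$
\|BA\|_p^p\gtrapprox Z_1Z_2n_4|Y| .
$$
Fix $\varepsilon>0$ and let $E=\{(a,b):\pi_A(a,b)>R^\varepsilon Z_1n_4/n_1\}$. Since $\sum_a\pi_A(a,b)\lessapprox Z_1n_4$, each $b$ occurs in $\lessapprox R^{-\varepsilon}n_1$ pairs from $E$. The definition of $\tau'$ gives
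$$
\|1_EA\|_p^p\lessapprox R^{-\theta\varepsilon}Z_1n_4|Y| .
$$
So $B1_EA$ is negligible by \eqref{e:prod2}. Applying \eqref{e:prod1} to $B(1-1_E)A$, we get
$$
\frac1{n_1}\sum_a\|F(\widehat S_a,Y)\|_p^p\gtrapprox R^{-\varepsilon}Z_2|Y| .
$$
Here $\varepsilon$ is arbitrary, and each term of the sum is $\lessapprox Z_2|Y|$. Hence a proportion $\gtrapprox1$ of the $t$-cubes $a$ satisfy $\|F(\widehat S_a,Y)\|_p^p\gtrapprox Z_2|Y|$. Let $S'$ be the part of $S$ in these cubes. Property (1) follows since $\widehat S_a\subset X[x;t,t']$ for $x$ in the cube $a$.
\end{proof}

\subsection{Coding by group elements}
Fix a large integer $J$. Put $\ell_J=\lfloor\log R/(2J^J)\rfloor$ and $\ell_k=J^{J-k}\ell_J$ for $0\le k\le J$. Call the numbers $\log R-j\ell_J$, $0\le j\le J^J$, \emph{grid times}. They are all at least $\frac12\log R$. Apply Lemma \ref{l:structure} successively to the pair $(0,\lfloor\frac14\log R\rfloor)$ and to all pairs of grid times. Call the resulting large set $S$.

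Let $f$ be a M\"obius map for which $X$ is admissible. Property (2) for the first pair gives $\diam f(\Lambda)\gtrsim R^{-1/4}$. For $x\in S$ choose $y\in f(\Lambda)$ in $R^{-1}(x+[0,1)^d)$. For each grid time $t$, use \eqref{e:track} to choose $\gamma_t\in\Gamma$ such that
$$
\varphi_t(z)=2^t(f\gamma_t(z)-y)
$$
lies in a fixed compact set. Put $\zeta_t=\varphi_t^{-1}(0)\in\Lambda$ and $\alpha_t=\varphi_t^{-1}(\infty)$. Since $\diam\varphi_t(\Lambda)\to\infty$, the point $\alpha_t$ is close to $\Lambda$. Thus $\zeta_t,\alpha_t$ are bounded and $|\zeta_t-\alpha_t|\asymp1$.

For $t<t'$, the element $g=\gamma_t^{-1}\gamma_{t'}=\varphi_t^{-1}\circ2^{t-t'}\varphi_{t'}$ satisfies
\begin{equation}\label{e:ends}
\|g\|\asymp2^{t'-t},\qquad g\infty=\zeta_t+\mathcal O(2^{t-t'}),\qquad g^{-1}\infty=\alpha_{t'}+\mathcal O(2^{t-t'}).
\end{equation}
Shrinking $S$ by a constant factor, we confine each $\zeta_t$ and each $\alpha_t$ to a fixed small ball.

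Now let $x$ be uniformly distributed in $S$. On each $t$-cube $\gamma_t$ takes $\mathcal O(1)$ values, and $\gamma_{t'}$ determines the $t'$-cube of $x$ up to $\mathcal O(1)$ choices. By property (2), each value of $\gamma_t^{-1}\gamma_{t'}$ has probability $\lessapprox2^{-s(t'-t)}$. Consequently, \emph{independent copies} of these elements, taken over consecutive intervals of length $\ell_k$, form an $\ell_k$-chain.

\subsection{Choice of a scale}
Let $H$ denote Shannon entropy. In this subsection $C$ depends only on $d$.

Divide $[\log R-\ell_0,\log R]$ into intervals $[t,t']$ of length $\ell_k$, and let $H_k$ be the sum of the entropies $H(\gamma_t^{-1}\gamma_{t'})$. Counting orbit points gives $0\le H_k\le C\ell_0$. So $H_{k+1}-H_k\le C\ell_0/J$ for some $k<J$. Put $\ell=\ell_{k+1}$. Then some interval of length $\ell_k$, with subdivision points $t_j=t_0+j\ell$, satisfies
$$
\sum_{j=1}^JH(g_j)\le H(g_1,\dots,g_J)+C\ell,\qquad g_j:=\gamma_{t_{j-1}}^{-1}\gamma_{t_j}.
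$$
From now on we index $\varphi,\zeta,\alpha$ by $j$ instead of $t_j$, so that $\varphi_j=2^\ell\varphi_{j-1}g_j$. Put
$$
q=2^{K\ell},\qquad N=q^2 .
$$
Let $\Upsilon$ be the pair $(\varphi_0,\varphi_J)$ rounded to precision $1/N$. Then $H(\Upsilon)\le CK\ell$. Consider the nonnegative numbers
$$
D_j^-=H(g_j)-H(g_j\mid\Upsilon,g_1,\dots,g_{j-1}),\qquad
D_j^+=H(g_j)-H(g_j\mid\Upsilon,g_{j+1},\dots,g_J).
$$
By the chain rule for entropy, $\sum_jD_j^\pm\le CK\ell$. So we can fix $i\in[2K,J-2K]$ with
\begin{equation}\label{e:deficit}
\sum_{i-2K<j\le i+2K}(D_j^-+D_j^+)\le CK^2\ell/J .
\end{equation}

Consider the tuples
$$
\mathbf u=(g_{i-2K+1},\dots,g_{i-K}),\quad
\mathbf v=(g_{i-K+1},\dots,g_i),\quad
\mathbf w=(g_{i+1},\dots,g_{i+2K}),
$$
and denote their products by $u,v,w$. Let $L\in\R^+\mathrm O(d)$ be the derivative $D\varphi_i(\zeta_i)$ rounded to precision $1/N$. Let $\phi$ be the map $z\mapsto L_{\varphi_i}\iota(z-\alpha_i)$ with both parameters rounded to precision $1/q$.

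The variables $\Upsilon,g_1,\dots,g_i$ determine $\phi$ up to $\mathcal O(1)$ choices. Indeed, for $g=g_1\cdots g_i$,
$$
L_{\varphi_i}=2^{i\ell}D\varphi_0(g\infty)L_g,\qquad\alpha_i=g^{-1}\infty+\mathcal O(1/N).
$$
The variables $\Upsilon,g_{i-K+1},\dots,g_J$ determine both $L$ and $\phi$ up to $\mathcal O(1)$ choices. For $L$ this follows from
$$
D\varphi_J(\zeta_J)=D\varphi_i(\zeta_i)\cdot2^{(J-i)\ell}D(g_{i+1}\cdots g_J)(\zeta_J),
$$
where the last factor has size $\asymp1$ and bounded derivative in $\zeta_J$. For $\phi$ we also use $\zeta_i=w\infty+\mathcal O(1/N)$ and $\alpha_i=v^{-1}\infty+\mathcal O(1/q)$.

Let $\PP$ be the law of $(\phi,\mathbf w,\mathbf v,L,\mathbf u)$. Let $\nu_{\mathbf u},\nu_{\mathbf w}$ be the products of the laws of the entries of $\mathbf u,\mathbf w$. Define the resampled measure
$$
\widetilde\PP(\phi,\mathbf w,\mathbf v,L,\mathbf u)=\PP(\phi)\,\nu_{\mathbf w}(\mathbf w)\,\PP(\mathbf v,L\mid\phi,\mathbf w)\,\nu_{\mathbf u}(\mathbf u),
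$$
with value zero when $\PP(\phi,\mathbf w)=0$. Then
$$
\E_\PP\log\frac{\PP}{\widetilde\PP}
=\big(H(\nu_{\mathbf w})-H(\mathbf w\mid\phi)\big)+\big(H(\nu_{\mathbf u})-H(\mathbf u\mid\phi,\mathbf w,\mathbf v,L)\big).
$$
By the preceding paragraph, up to $\mathcal O(1)$ the first term is at most the sum of $D_j^-$ over the entries of $\mathbf w$. Likewise the second is at most the sum of $D_j^+$ over the entries of $\mathbf u$. Jensen's inequality and \eqref{e:deficit} give
\begin{equation}\label{e:cost}
\widetilde\PP(\operatorname{supp}\PP)\gtrsim2^{-CK^2\ell/J}.
\end{equation}

\subsection{End of the proof}
We first compute how $\varphi_i$ depends on $\mathbf u$. The special conformal maps
$$
\Psi_k(z)=\iota(\iota(z)-k)=z-Q(z)k+\mathcal O(|k|^2),\qquad Q(z):=|z|^2I-2zz^T,
$$
satisfy $\Psi_k\Psi_{k'}=\Psi_{k+k'}$ and $L\Psi_kL^{-1}=\Psi_{L^{-T}k}$. On the support of $\widetilde\PP$ put
$$
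\zeta=w\infty,\quad\alpha=(uv)^{-1}\infty,\quad\alpha'=v^{-1}\infty,\qquad
\Phi_\alpha(z)=L\Psi_{\iota(\alpha-\zeta)}(z-\zeta).
$$
Thus $\Phi_\alpha$ is the M\"obius map with zero $\zeta$, pole $\alpha$, and derivative $L$ at $\zeta$. We have
$$
\Phi_\alpha=\Psi_{\chi(u^{-1}\infty)/q}\circ\Phi_{\alpha'},\qquad
\chi(z):=qL^{-T}\big(\iota(v^{-1}z-\zeta)-\iota(\alpha'-\zeta)\big).
$$
The map $\chi$ does not depend on $\mathbf u$. It vanishes at $\infty$, its pole is $v\zeta$, and $|L_\chi|\asymp1$. So it satisfies the assumptions of Lemma \ref{l:fourier} for the chain with product $u^{-1}$.

Put $z_0=\phi(\zeta)$. On the support of $\widetilde\PP$ the data $(\phi,\mathbf w,\mathbf v,L)$ come from some point of $S$. Hence $\Phi_{\alpha'}\phi^{-1}(z)=z-z_0+\mathcal O(1/q)$ in $C^1$ on bounded sets. The function
$$
\psi(z)=q\big(\Phi_{\alpha'}\phi^{-1}(z)-z+z_0\big)-Q(z-z_0)\,\chi(u^{-1}\infty)
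$$
is therefore bounded in $C^1$ on bounded sets. If all five variables come from a point $x\in S$, then by \eqref{e:ends} the parameters of $\Phi_\alpha$ and $\varphi_i$ differ by $\mathcal O(1/N)$. In that case, on bounded sets,
\begin{equation}\label{e:shape}
\varphi_i\phi^{-1}(z)=z-z_0+\psi(z)/q+\mathcal O(1/N).
\end{equation}

Let $Y$ be the set given by Lemma \ref{l:structure} for the pair $(t_i,t_{i+2K})$. Let $X^\phi$ consist of the points $\tilde x\in\mathbb Z^d$, $|\tilde x|\le C'N$, whose cubes $N^{-1}(\tilde x+[0,1)^d)$ meet $\phi(\Lambda)$. Here $C'$ is a large constant. We can split $X^\phi$ into $\mathcal O(1)$ sets $N\mu+X^\mu$, with $\mu\in\mathbb Z^d$ and $X^\mu$ admissible. Let $A^\mu,B^\mu$ be the factors \eqref{e:fft} for $(X^\mu,Y)$, with $N_1=N_2=q$. They depend only on $\phi$. Put
$$
\Theta^\mu(a,b)=e\big(\psi(\mu+a/q)\cdot b\big),\qquad
\mathcal G=\sum_\mu\|B^\mu\Theta^\mu A^\mu\|_p^p .
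$$
We compare a lower and an upper bound for $\mathcal G$.

\smallskip\noindent\emph{Lower bound.} Let $x\in S$. By \eqref{e:shape}, to each $\hat x\in X[x;t_i,t_{i+2K}]$ we can assign a point $\tilde x=N\mu+qa+x'\in X^\phi$ such that
$$
\hat x/N=\tilde x/N+z_1+\psi(\mu+a/q)/q+\mathcal O(1/N),
$$
where $z_1$ does not depend on $\hat x$. This assignment has bounded multiplicity. For $y=qb+y'\in Y$, the entry $e(\hat x\cdot y/N)$ then equals
$$
e(\tilde x\cdot y/N)\,\Theta^\mu(a,b)\,e(z_1\cdot y)
$$
up to factors covered by (S). Arguing as for \eqref{e:fft} and using Lemma \ref{l:structure}(1), we get
\begin{equation}\label{e:lower}
\mathcal G\gtrsim\|F(X[x;t_i,t_{i+2K}],Y)\|_p^p\gtrapprox N^{\tau'}|Y|\qquad\text{on }\operatorname{supp}\PP .
\end{equation}

\smallskip\noindent\emph{Upper bound.} Fix $\phi$ and $\mu$. We check \eqref{e:decor} for the measure $\widetilde\PP(\phi,\cdot)/\PP(\phi)$, which has mass at most $1$. Let $|a-a'|,|b-b'|\ge q^{3/4}$, and put $z=\mu+a/q$, $z'=\mu+a'/q$. The part of $(\psi(z)-\psi(z'))\cdot(b-b')$ which depends on $\mathbf u$ is $-\xi\cdot\chi(u^{-1}\infty)$, where
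$$
\xi=\big(Q(z-z_0)-Q(z'-z_0)\big)(b-b'),\qquad|\xi|\lesssim q .
$$
If $|\xi|\ge q^{1/4}$, then the average over $\mathbf u$ has modulus at most $2^{-\eta_2\ell}$ by Lemma \ref{l:fourier}.

The vector $\xi$ is an affine function of $z_0$. Its derivative in the direction of $z-z'$ has length $2|z-z'||b-b'|\ge2q^{1/2}$. So $|\xi|<q^{1/4}$ forces $z_0=\phi(w\infty)$ to lie within $q^{-1/4}$ of a fixed hyperplane. This implies $|P(w\infty)|\lesssim q^{-1/4}\le2^{-2K_2\ell}$ for a fixed polynomial $P$ as in \eqref{e:spheres}. That event has $\nu_{\mathbf w}$-measure at most $2^{-\eta_1\ell}$.

Thus \eqref{e:decor} holds with $\eta=\eta_2/K$. Lemma \ref{l:phases} gives $\E_{\widetilde\PP}\,\mathcal G\lesssim N^{\tau-\eta'}|Y|$.

\smallskip
Together with \eqref{e:cost}, \eqref{e:lower} and \eqref{e:theta}, this yields
$$
2^{K\eta'\ell}\lessapprox2^{CK^2\ell/J}.
$$
The numbers $C,K,\eta'$ do not depend on $J$, and $\ell\gtrsim\log R$ for fixed $J$. Taking $J>CK/\eta'$ gives a contradiction. This proves Proposition \ref{p:main}.

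\section{Proofs of Theorems \ref{t:main} and \ref{t:flat}}

We first transfer Corollary \ref{c:matrix} to the phase which occurs in scattering theory. Here $\Lambda\subset\mathbb S^{n-1}\subset\R^n$, and the large parameter is $1/h$.

\begin{lemm}\label{l:hyp}
Let $p>2$ and $(p-2)c\le\delta-\df$. Let $Z,Z'\subset\Lambda$ be $h$-separated sets at distance $\gtrsim1$ from each other. Then the matrix $\mathcal K=(h^{\delta/2}|x-y|^{2i/h})_{x\in Z,\,y\in Z'}$ satisfies
$$
\|\mathcal K\|\lessapprox h^{-c},\qquad\|\mathcal K\|_p^p\lessapprox h^{-\delta}.
$$
\end{lemm}

\begin{proof}
Split $Z,Z'$ into $\mathcal O(1)$ small pieces and project stereographically. Up to unimodular row and column factors, we may then assume that $Z,Z'$ lie in disjoint bounded balls in $\R^d$. Let $q\asymp h^{-1/2}$ be a power of $2$. Group the points into cells of diameter $\mathcal O(1/q)$, with $1/q$-separated centers $x_a\in Z$ and $y_b\in Z'$.

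Expand the phase to first order at $(x_a,y_b)$. The remainder is a function of $(x_a,q(x-x_a))$ and $(y_b,q(y-y_b))$ with bounded derivatives. By (S) it suffices to estimate $BwA$, where $w(a,b)=|x_a-y_b|^{2i/h}$ and
$$
A_b(a,y)=q^{-\delta/2}e^{2i\,\iota(y_b-x_a)\cdot(y-y_b)/h},\qquad
B_a(x,b)=q^{-\delta/2}e^{2i\,\iota(x_a-y_b)\cdot(x-x_a)/h}.
$$
Each block has entries $q^{-\delta/2}e(q\,\xi\cdot\xi')$. Here $\xi,\xi'$ run over bounded subsets of M\"obius images of $\Lambda$, with $\mathcal O(1)$ points in each ball of radius $1/q$. Round these points to $q^{-1}\mathbb Z^d$ using (S). This reduces each block to $\mathcal O(1)$ matrices $F(X,Y)$.

Corollary \ref{c:matrix} now gives $\|A\|,\|B\|\lessapprox q^c$, as well as $\|A\|_p^p\lessapprox|Z'|\lesssim h^{-\delta}$ and $\|B_a1_S\|_p^p\lessapprox|S|$. The first claim follows at once, and the second follows from \eqref{e:prod2}.
\end{proof}

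\begin{proof}[Proof of Theorem \ref{t:main}]
The inequality $\df<\delta$ is part of Theorem \ref{t:flat}, proved below. Put $h=1/R$. Fix $\beta_0>\beta$, $\rho\in(0,1)$, $\varepsilon_0\in(0,1/3)$, and let $\Omega=[1-2h,1+2h]+ih[-\beta_0,1]$.

We use the following results from \cite[\S2.2, Proposition 2.1, Lemma 3.2 and the end of \S3]{Dy}, with $\rho'=\rho$. The rescaled resonances $h\lambda\in\Omega$ are poles of the inverse of a holomorphic Fredholm family $\mathcal P_h(\omega)$ between Hilbert spaces. There are holomorphic families $\mathcal Z,\mathcal A$ such that, for small $h$,
$$
1-\mathcal A(\omega)=\mathcal Z(\omega)\mathcal P_h(\omega),\qquad\|\mathcal A(1+ih/3)\|\le1/2 .
$$
Up to $\mathcal O(h^\infty)$ in Hilbert--Schmidt norm, $\mathcal A(\omega)$ is a sum of $\mathcal O(1)$ operators $J_-\widetilde{\mathcal A}J_+$ with $\|J_-\|\|J_+\|\lesssim h^{-\beta_0-\varepsilon_0}$. The middle factor acts on $L^2(\R^+_w\times\mathbb S^{n-1}_y)$ and has the form
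\begin{gather*}
\widetilde{\mathcal A}=\psi_-(y)\,\mathcal B\,\psi_+(y)\,\psi_0(w)\,\widetilde\psi(hD_w),\\
\mathcal Bv(w,y)=(2\pi h)^{\frac{1-n}2}\int_{\mathbb S^{n-1}}\Big|\frac{y-y'}2\Big|^{2iw/h}\psi(y,y')\,v(w,y')\,dy' .
\end{gather*}
The cutoffs $\psi_\pm,\psi_0$ are bounded by $1$ and supported within $\mathcal O(h^\rho)$ of $\Lambda$ and of $1$ respectively. The functions $\widetilde\psi\in C_0^\infty(\R)$ and $\psi$ are smooth and independent of $h$, and $\psi$ vanishes near the diagonal.

By a partition of unity and (S), we may replace $\psi$ by the indicator of a product of two separated caps. Let $[y]$ be a point nearest to $y$ in a maximal $h^\rho$-separated subset of $\Lambda$. Replacing $(w,y,y')$ by $(1,[y],[y'])$ changes the phase of $\mathcal B$ by a smooth function of the bounded variables
$$
h^{-\rho}(w-1),\quad[y],\quad h^{-\rho}(y-[y]),\quad[y'],\quad h^{-\rho}(y'-[y']).
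$$
All derivatives of this function are $\mathcal O(h^{\rho-1})$. By (S), the replacement costs a factor $h^{-C(1-\rho)}$, with $C$ depending only on $n$.

The new operator is a tensor product. Its factor $\psi_0\widetilde\psi(hD_w)$ has Hilbert--Schmidt norm $\lesssim h^{(\rho-1)/2}$. Apart from bounded cutoffs, the kernel of the other factor is constant on products of cells of measure $\lesssim h^{\rho(n-1)}$, and Lemma \ref{l:hyp} applies to it. Take $\beta_0-\beta$, $1-\rho$ and $\varepsilon_0$ small in terms of $\varepsilon$. For $p$ as in Lemma \ref{l:hyp} we obtain, uniformly in $\Omega$,
\begin{equation}\label{e:final}
\|\mathcal A(\omega)\|\lesssim h^{\sigma-\delta/2-c-\varepsilon},\qquad
\|\mathcal A(\omega)\|_p^p\lesssim h^{p(\sigma-\delta/2)-\delta-\varepsilon}.
\end{equation}

If $\sigma>\sigma_\Gamma$, then $\sigma>\delta/2+c$. So $1-\mathcal A(\omega)$ is invertible throughout $\Omega$ for small $h$, and there are no resonances there.

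Otherwise $c>0$. Take $p=2+(\delta-\df)/c$, so that $\delta-p(\sigma-\delta/2)=m(\sigma)$. Let $k\ge p$ be an integer and put $\mathcal D(\omega)=\det(1-\mathcal A(\omega)^k)$. We have
$$
1-\mathcal A^k=(1+\mathcal A+\dots+\mathcal A^{k-1})\mathcal Z\mathcal P_h .
$$
By Gohberg--Sigal theory, as in \cite[\S4]{Dy} for $k=2$, each resonance gives a zero of $\mathcal D$ of at least the same multiplicity.

Weyl's inequality bounds the sum of the $p$-th powers of the moduli of the eigenvalues of $\mathcal A$ by $\|\mathcal A\|_p^p$. We have $\log(1+t^k)\lesssim t^p$ for $t\ge0$, and $-\log(1-t^k)\lesssim t^p$ for $0\le t\le1/2$. Thus \eqref{e:final} gives
$$
\sup_\Omega\log|\mathcal D|\le Ch^{-m(\sigma)-\varepsilon},\qquad
\log|\mathcal D(1+ih/3)|\ge-Ch^{-m(\sigma)-\varepsilon}.
$$
Jensen's inequality, applied after rescaling $\Omega$ to unit size, bounds the number of zeros in $[1,1+h]+ih[-\beta,1/2]$ by $Ch^{-m(\sigma)-\varepsilon}$. This proves \eqref{e:new}.
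\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
(1) We work in the ball model with center $o$. There is $c_0>0$ such that every ball of radius $\rho\le1$ centered on $\Lambda$ contains a point of $\Lambda$ at distance at least $c_0\rho$ from any given hypersphere of $\mathbb S^d$. Otherwise, rescaling by \eqref{e:track} and passing to a limit would put a nonempty open subset of $\Lambda$ inside a hypersphere. Expanding this subset by powers of an element of $\Gamma$ would put all of $\Lambda$ inside a hypersphere, contrary to the definition of $d$.

Let $\Sigma$ be a hypersphere of radius $r$. By the property just proved and Ahlfors regularity, shrinking a neighborhood of $\Sigma$ by a fixed factor removes a fixed proportion of its Patterson--Sullivan measure. Hence there is $s_0<\delta$ such that, for $\rho\le r$, the part of $\Lambda$ within $\rho$ of $\Sigma$ is covered by $\mathcal O((r/\rho)^{s_0})$ balls of radius $\rho$. Since $\dim\Sigma=d-1$, we may also take $s_0\le d-1$. Put $s_1=\max(s_0,\delta/2)$.

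Let $P$ be an affine function on $\R^{d+1}$ of norm $\asymp1$. The set $\{|P|\lesssim\rho\}\cap\mathbb S^d$ lies either in a ball of radius $\mathcal O(\sqrt\rho)$, or within $\mathcal O(\rho/r)$ of a hypersphere of radius $r\ge\sqrt\rho$. We have $(r^2/\rho)^{s_0}r^{-\delta}\le\rho^{-s_1}$ for $\sqrt\rho\le r\le1$. So in both cases $\Lambda\cap\{|P|\lesssim\rho\}$ is covered by $\mathcal O(\rho^{-s_1})$ balls of radius $\rho$.

Now let $\gamma\in\mathcal T(V,V';T,1/T)$ and $\|\gamma\|\asymp2^t$, with $t$ an integer. Let $\xi_\pm\in\mathbb S^d$ be the directions of $\gamma^{\pm1}o$. They lie within $\mathcal O(2^{-t})$ of $\Lambda$, and the Cartan decomposition gives
$$
\gamma=\tfrac12\|\gamma\|\,(1,\xi_+)(1,-\xi_-)^T+\mathcal O(1).
$$
Fix unit vectors $v\in V$ and $v'\perp V'$. Then $|v'\cdot\gamma v|\le1$, so
$$
|v'\cdot(1,\xi_+)|\;|v\cdot(1,-\xi_-)|\lesssim2^{-t}.
$$
For some integer $j\in[0,t]$ the two factors are therefore $\lesssim2^{-j}$ and $\lesssim2^{j-t}$ respectively.

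The geodesic from $o$ to $\gamma o$ passes at bounded distance from a point $\gamma_1o$ with $\gamma_1\in\Gamma$ and $\|\gamma_1\|\asymp2^j$. A $2^{-j}$-ball containing $\xi_+$ determines $\gamma_1$ up to $\mathcal O(1)$ choices. A $2^{j-t}$-ball containing $\xi_-$ does the same for $\gamma^{-1}\gamma_1$. Summing over $j$ and $t$, we get
$$
|\mathcal T(V,V';T,1/T)|\lesssim T^{s_1}\log T .
$$
Thus $\df\le s_1$, which proves (1).

(2) Taking $V=V'$ shows that $\df$ is at least the critical exponent of any reducible subgroup. For the converse, let $\mathcal T=\mathcal T(V,V';T,T^{-K})$ be nonempty, and let $\Gamma'$ be generated by $\mathcal T\mathcal T^{-1}$. We claim that $\Gamma'$ is reducible once $K$ and $T$ are large in terms of $\Gamma$.

Suppose not. A loxodromic element of $\Gamma'$ has a simple real eigenvalue, so the commutant of $\Gamma'$ is $\R$. By Burnside's theorem, the full matrix algebra has a basis consisting of products of at most $(d+2)^2$ elements of $\mathcal T\mathcal T^{-1}$. These are words of length $\mathcal O(\log T)$ in fixed generators of $\Gamma$. By Liouville's inequality, the determinant of this basis has modulus at least $T^{-C}$.

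Let $\Pi$ be the orthogonal projection onto $V'$. Each basis element $g$ satisfies $\|(1-\Pi)g\Pi\|\le T^{C-K}$. With a larger $C$, the same then holds for every matrix $g$ of norm $1$. This is false for $K>C$, which proves the claim.

Finally, $\Gamma$ is word hyperbolic, so it has the rapid decay property \cite{Ha}. That is, convolution with a function supported on words of length at most $t$ has norm on $\ell^2(\Gamma)$ at most $C(1+t)^C$ times the $\ell^2$ norm of the function. Hence the $j$-th convolution power of $1_{\mathcal T}*1_{\mathcal T^{-1}}$ has $\ell^2$ norm at most $(|\mathcal T|\log^CT)^j$, while its $\ell^1$ norm is $|\mathcal T|^{2j}$. Its support therefore has at least $(|\mathcal T|/\log^CT)^{2j}$ elements. All of them lie in $\Gamma'$ and have norm at most $T^{2j}$. Letting $j\to\infty$, we obtain $|\mathcal T|\le T^{\delta(\Gamma')}\log^CT$, where $\delta(\Gamma')$ is the critical exponent. This proves (2).
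\end{proof}

\end{document}
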